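\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[left=1.0in,right=1.0in,top=1.25in,bottom=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{\indent\sc Theorem}[section]
\newtheorem{lemm}[theo]{\indent\sc Lemma}
\newtheorem{cor}[theo]{\indent\sc Corollary}
\newtheorem{prop}[theo]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{\indent\sc Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\ca}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Ze}{\mathcal Z}
\newcommand{\Rr}{\mathcal R}
\newcommand{\D}{\mathfrak D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
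\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Centralizer Algebras for $q$-Deformations of Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the universal $C^*$-algebra of the tube algebra of $\Rep(K_q)$, together with all centralizer algebras and the bimodules between them, for every simply connected compact simple Lie group $K$ and all $0<q<1$. It is a $C^*$-algebra over the fundamental alcove, glued by parabolic induction from pieces of the full group $C^*$-algebras of the centralizers in $K_\C$ of elements of $K$. We deduce that its isomorphism class is the same for all $0<q<1$, and differs from the class at $q=1$. Independence of $q$ extends to all connected semisimple $K$, to all $3$-cocycle twists, and to the full group $C^*$-algebras of complex semisimple quantum groups. For $K=SU(2)$ we recover the theorem of Ghosh and Jones on the Temperley--Lieb--Jones categories.
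\end{abstract}

\maketitle

\section{Introduction}

The tube algebra $\A$ of a rigid $C^*$-tensor category plays the part of a group algebra. Its $*$-representations describe the unitary Drinfeld center of the ind-category \cite{PSV}, and the approximation and rigidity properties of \cite{PV} can be read from its universal $C^*$-algebra $C^*(\A)$. Ghosh and Jones \cite{GJ} constructed this completion. They attached to each simple object $V$ a unital corner $C^*(\A_{V,V})$, the \textit{centralizer algebra} of weight $V$. For the unit object this is the completed fusion algebra.

The main theorem of \cite{GJ} computes the centralizer algebras of the categories $TLJ(\delta)$, which are all abelian. For $\delta>2$ the spectrum in weight $k$ is a space $X_k$, built from circles and at most one interval, which does not change with $\delta$. The value $\delta=2$ gives a second family of spaces $Y_k$. Since $TLJ(q+q^{-1})$ is a twist of $\Rep(SU_q(2))$, one would like such a theorem for the $q$-deformation $K_q$ of any compact semisimple group. There the centralizer algebras are usually not abelian, and knowing their spectra does not determine them.

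Several parts of this problem have been solved. Neshveyev and Yamashita \cite{NY} showed that $\A$ is a full corner of the convolution algebra of the Drinfeld double $G_q$ of $K_q$. Arano \cite{Ar} proved that an irreducible admissible representation of $G_q$ whose parameter has small imaginary part is unitary exactly when its counterpart for $G=K_\C$ is. For $SU(n)$ this gives the whole unitary dual as a set. The \textit{reduced} algebra of $G_q$, which sees only the unitary principal series, has an explicit description \cite{VY,MV}. Giselsson \cite{Gi} proved that the function algebra $C(K_q)$ is independent of $q$. As far as we know, neither the structure of the universal algebra $C^*(\A)$ nor its independence of $q$ has been established in higher rank. We settle both questions in all types.

Let $K$ be simply connected and simple, and let $\Delta$ be the closed fundamental alcove. For $x\in\Delta$ put
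\[
s_x=\exp(2\pi ix),\qquad L_x=Z_G(s_x),\qquad K_x=L_x\cap K .
\]
The group $L_x$ is a connected complex reductive group, and depends only on the open face containing $x$. Let $\Rr_x$ be the set of classes of its irreducible unitary representations with real infinitesimal character. For a unitary representation $\pi$ of $L_x$ and a finite dimensional unitary representation $V$ of $K$, write $\pi(V)=(H_\pi\ot V)^{K_x}$. An element $\beta\in C^*(L_x)\ot\Hom(V,W)$ compresses to an operator $\beta[\pi]:\pi(V)\to\pi(W)$.

Let $U_x\subseteq\Delta$ be the union of the open faces whose closures contain $x$. It is open in $\Delta$. For $y\in U_x$, the group $L_y$ is a Levi factor of the parabolic subgroup $Q\subseteq L_x$ whose roots satisfy $\alpha(y-x)\ge0$. Fix $\ell>0$ and put
\[
\Ind_y^x\pi=\Ind_Q^{L_x}\big(\pi\ot\xi_{\ell(y-x)}\big),
\]
where $\xi_u$ is the unitary character $ke^p\mapsto e^{i(u,p)}$, written in the Cartan decomposition. Frobenius reciprocity identifies $(\Ind_y^x\pi)(V)$ with $\pi(V)$.

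\begin{defi}
Let $\D_\ell(V,W)$ be the space of families of operators $f(y,\pi):\pi(V)\to\pi(W)$, indexed by $y\in\Delta$ and $\pi\in\Rr_y$, with the following property. Every $x\in\Delta$ has a neighborhood $S\subseteq U_x$ and an element $\beta\in C^*(L_x)\ot\Hom(V,W)$ such that
\begin{equation}\label{local}
f(y,\pi)=\beta[\Ind_y^x\pi]\qquad(y\in S,\ \pi\in\Rr_y).
\end{equation}
We use pointwise operations and the supremum norm.
\end{defi}

\begin{theo}\label{main}
Let $\A$ be the tube algebra of $\Rep(K_q)$, where $0<q<1$, and put $\ell=2\pi/|\log q|$. There are isometric isomorphisms
\[
C^*(\A)_{V,W}\cong\D_\ell(V,W)
\]
for all $V,W$, compatible with products and adjoints. In particular $C^*(\A_{V,V})\cong\D_\ell(V,V)$. Moreover, for every $x$ and every compact $S\subseteq U_x$, the restrictions to $S$ of the elements of $\D_\ell(V,W)$ are exactly the families \eqref{local}.
\end{theo}

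The quantum group has disappeared from the right hand side, and $q$ enters only through the size of the alcove. This leads to the following general form of the dichotomy between $\delta>2$ and $\delta=2$.

\begin{theo}\label{indep}
\begin{enumerate}
\item Let $K$ be simply connected and simple, and let $q,q'\in(0,1]$. The tube $C^*$-algebras of $\Rep(K_q)$ and $\Rep(K_{q'})$ are isomorphic if and only if $q,q'<1$ or $q=q'=1$. In that case an isomorphism can be chosen to preserve every centralizer algebra.
\item Let $K$ be any compact connected semisimple group, and let $\omega$ be a $\mathbb T$-valued $3$-cocycle on the dual of its center. The twisted categories $\Rep(K_q)^\omega$, $0<q<1$, have isomorphic tube $C^*$-algebras, by isomorphisms preserving every centralizer algebra.
\item For simply connected semisimple $K$, the full group $C^*$-algebras of the complex quantum groups $G_q$, $0<q<1$, are all isomorphic.
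\end{enumerate}
\end{theo}

For example, for each $n\ge2$ the rigid $C^*$-tensor categories with the fusion rules of $SU(n)$ have exactly two tube $C^*$-algebras up to isomorphism (Corollary \ref{sun}). Theorem \ref{main} takes the classical algebras $C^*(L_x)$ as its input. We do not compute the unitary duals of these groups, and we do not describe the tensor product of representations of $\A$.

The proof lets the rotations of the annulus act by the holonomy of a Knizhnik--Zamolodchikov (KZ) equation with coefficients in a representation of $L_x$. The equation is a variant of the cyclotomic KZ equations of \cite{En,Br,DNTY}. We also use the known passage between rational and trigonometric KZ equations; see \cite{EG}. The shape of the answer was suggested by the reduction to real central character for affine Hecke algebras \cite{Lu,BM}, by Solleveld's scaling maps \cite{So}, and by the gluing over the alcove in \cite{LN}.

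Section 2 collects the background. In Section 3 we construct annular modules, and in Section 4 we determine their submodules and find the irreducible $*$-representations. Section 5 proves Theorem \ref{main} and the independence of $q$. Section 6 treats $TLJ(\delta)$ and the case $q=1$.

\section{Preliminaries: Annular Algebras and Complex Groups}

\subsection{Annular algebras}
We follow \cite{GJ} and suppress associators. For objects $V,W$ of a rigid $C^*$-tensor category $\ca$, put
\[
\A_{V,W}=\bigoplus_{X\in\Irr(\ca)}\Mor(X\ot V,W\ot X).
\]
We call $X$ the \textit{loop}. Arbitrary loops are allowed, subject to the relation $f(u\ot1)=(1\ot u)f$ for morphisms $u$ between loops. The product is $f\cdot g=(f\ot1)(1\ot g)$. The involution $\#$ takes the adjoint and bends the loop, using standard solutions $R_X\in\Mor(\mathbf1,\bar X\ot X)$ and $\bar R_X\in\Mor(\mathbf1,X\ot\bar X)$ of the conjugate equations. This gives the annular category, which contains $\ca$ as the morphisms with trivial loop. The tube algebra is the sum of the $\A_{V,W}$ over simple $V,W$. We write $C^*(\A)_{V,W}$ for the completion in the universal norm, and $C^*(\A_{V,V})$ when $V=W$.

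A \textit{module} is a linear functor from the annular category to vector spaces, and a $*$-representation is a $*$-functor to Hilbert spaces. We use the usual facts about corners. If $F$ is a simple module with $F(V)\ne0$, then $F(V)$ is simple over $\A_{V,V}$. Such an $F$ is a subquotient of a module $F'$ as soon as $F(V)$ is a subquotient of $F'(V)$.

The \textit{rotation} $\rot_{X,Y}\in\A_{X\ot Y,Y\ot X}$ is $(1_Y\ot\bar R_X)(R_X^*\ot1_Y)$, with loop $\bar X$. The conjugate equations show that it is unitary, and that any $f\in\A_{V,W}$ with loop $X$ factors as
\begin{equation}\label{factor}
f=(1_W\ot\bar R_X^*)\cdot\rot_{\bar X,W\ot X}\cdot\big((1_{\bar X}\ot f)(R_X\ot1_V)\big).
\end{equation}
The next lemma is the familiar universal property of the horizontal trace; compare \cite{BHLZ}.

\begin{lemm}\label{trace}
Let $F$ be a linear functor on $\ca$, with natural isomorphisms $\tau_{X,Y}:F(X\ot Y)\to F(Y\ot X)$ satisfying
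\begin{equation}\label{hex}
\tau_{X\ot Y,Z}=\tau_{Y,Z\ot X}\,\tau_{X,Y\ot Z}.
\end{equation}
Then $F$ extends uniquely to the annular category so that $F(\rot_{X,Y})=\tau_{X,Y}$. If $F$ is a $*$-functor and $\tau$ is unitary, the extension is a $*$-functor.
\end{lemm}

\begin{proof}
Define $F(f)$ by replacing $\rot$ with $\tau$ in \eqref{factor}. Naturality in the first variable shows that this respects the relation between loops. By \eqref{hex} we have $\tau_{\mathbf1,Y}=1$, so the definition extends $F$. Suppose $f$ and $g$ have loops $X$ and $Y$. In $F(f\cdot g)$, split $\tau_{\bar Y\ot\bar X}$ into two steps by \eqref{hex}. Naturality moves $f$ and $R_X$ after the first step and $\bar R_Y^*$ before the second, which gives $F(f)F(g)$. Naturality and the conjugate equations give $F(\rot)=\tau$. The remaining claims hold because $\ca$ and the unitaries $\rot_{X,Y}$ generate the annular category.
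\end{proof}

\subsection{The Drinfeld category}
From now on $K$ is simply connected and simple, unless we say otherwise. Let $T$ be a maximal torus, $\mathcal W$ the Weyl group, and $\h\subseteq\g$ the complexified Lie algebras. We identify $\h$ with $\h^*$ by the invariant form for which short roots have squared length $2$. Real and imaginary parts in $\h$ refer to the real span $\h_\R$ of the roots. Let $\rho$ be half the sum of the positive roots, $V[\mu]$ a weight space, and $\chi_X$ the character of $X$. Choose root vectors with $e_\alpha^*=e_{-\alpha}$ and $(e_\alpha,e_{-\alpha})=1$. The invariant tensor is
\[
\Omega=\Omega_\h+\sum_\alpha\Omega_\alpha,\qquad\Omega_\alpha=e_\alpha\ot e_{-\alpha},
\]
and $C$ denotes the corresponding Casimir element. A superscript $(1)$ indicates the action on the first factor of $X\ot Y$, and $\Sigma$ is the flip.

Put $\hbar=2i/\ell$, so that $q=e^{\pi i\hbar}$. For operators $a,b$ with purely imaginary spectra, the equation
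\begin{equation}\label{fuchs}
\frac{d\psi}{dw}=\Big(\frac aw+\frac b{w-1}\Big)\psi
\end{equation}
has fundamental solutions $\psi_0\sim w^a$ at $0$ and $\psi_1\sim(1-w)^b$ at $1$. Set $\Phi(a,b)=\psi_1^{-1}\psi_0$. The \textit{Drinfeld category} $\ca$ has the objects, morphisms and tensor product of $\Rep(K)$. Its associator is $\Phi(\hbar\Omega_{12},\hbar\Omega_{23})$, its braiding is $\sigma=\Sigma e^{\pi i\hbar\Omega}$, and its twist is $\theta=e^{\pi i\hbar C}$. It is unitarily equivalent to $\Rep(K_q)$ as a braided tensor category \cite{KL,NT1,NT2}, and we work with it throughout.

The twist gives the positive dimensions $d(X)=\chi_X(q^{2\rho})$, so it is compatible with standard solutions. For simple $X$ we may therefore take $R_X$ and $\bar R_X$ to be the classical solutions multiplied by $(d(X)/\dim X)^{1/2}$. We will use the standard value of the Hopf link: if $M$ is simple with highest weight $\Lambda$, the partial trace over $X$ of $\sigma_{X,M}\sigma_{M,X}$ is $\chi_X(q^{2(\Lambda+\rho)})$.

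Let $z_X\in\A_{V,V}$ be $\sigma_{X,V}$, with loop $X$. By naturality of the braiding these elements commute with all annular morphisms. They define an action of the complexified representation ring $\Ze$ of $K$.

\begin{prop}\label{free}
The $\Ze$-module $\A_{V,V}$ is free of rank $\sum_\mu(\dim V[\mu])^2$.
\end{prop}

\begin{proof}
Let $\mathcal F=\bigoplus_{X\in\Irr(\ca)}\bar X\ot X$ with its braided product. This algebra is isomorphic to the locally finite part of the simply connected form of $U_q(\g)$. Its invariants are spanned by the $R_X$ and form a copy of $\Ze$. The separation of variables theorem says that multiplication gives $\mathcal F\cong\Ze\ot\mathcal H$, where each simple object $E$ occurs in $\mathcal H$ with multiplicity $\dim E[0]$. This is due to Joseph and Letzter \cite{JL,Ba}; see \cite{VY} for both statements at any $q$ which is not a root of unity.

The map $f\mapsto(1_{\bar X}\ot\sigma_{X,V}^{-1}f)(R_X\ot1_V)$ identifies $\A_{V,V}$ with $\Mor(V,\mathcal F\ot V)$. It turns multiplication by $z_Y$ into multiplication by $R_Y$. Hence $\A_{V,V}\cong\Ze\ot\Mor(V,\mathcal H\ot V)$, and the second factor has dimension $\dim(V\ot\bar V)[0]$.
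\end{proof}

\subsection{Complex groups}\label{complex}
Let $r$ be the rank. The alcove is given by $a_j(x)\ge0$ for $0\le j\le r$, where $a_1,\dots,a_r$ are the simple roots and $1-a_0$ is the highest root. The roots of $L_x$ are those with $\alpha(x)\in\Z$. The linear parts of the $a_j$ that vanish at $x$ form a set of simple roots for $L_x$. We write $\alpha>_x0$ for the corresponding positive roots and $\rho_x$ for half their sum. The parabolic subgroups in the introduction are standard for this choice, so $\Ind_y^x\Ind_{y'}^y=\Ind_{y'}^x$.

We regard $L_x$ as a real group, with Cartan decomposition $\mathfrak l_x=\mathfrak k_x\oplus\p_x$, $\p_x=i\mathfrak k_x$. Induction is normalized, and is exact on Harish-Chandra modules. For a weight $\mu$ and $\nu\in\h$, let $\C_{\mu,\nu}$ be the character $te^p\mapsto t^{-\mu}e^{(\nu,p)}$ of $T_\C=T\exp\h_\R$. Inducing it from the Borel subgroup gives the principal series $I(\mu,\nu)$ of $L_x$. We need the following classical facts \cite{Du,Kn}.
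\begin{enumerate}
\item[(a)] Every simple Harish-Chandra module is a subquotient of some $I(\mu,\nu)$. Those with an invariant inner product correspond bijectively to the irreducible unitary representations.
\item[(b)] The composition factors of $I(\mu,\nu)$ depend only on the orbit of $(\mu,\nu)$ under the Weyl group of $L_x$. The Hermitian dual of $I(\mu,\nu)$ is $I(\mu,-\bar\nu)$.
\item[(c)] If $(p_k)$ is an orthonormal basis of $\p_x$, the real Casimir element $\sum_k\big(p_k^2-(ip_k)^2\big)$ acts on $I(\mu,\nu)$ by $(\nu,\nu)+(\mu,\mu)-4(\rho_x,\rho_x)$.
\item[(d)] The infinitesimal character determines the Weyl group orbit of $\im\nu$. This orbit is a continuous function on the unitary dual, since the infinitesimal character is continuous \cite{BD}.
\end{enumerate}
A simple module has \textit{real infinitesimal character} if $\im\nu=0$.

For a Harish-Chandra module $N$ of $L_x$, put $N(V)=(N\ot V)^{K_x}$. This space is finite dimensional. Every irreducible representation of $K_x$ occurs in a representation of $K$, so $N\mapsto N(\,\cdot\,)$ is exact and faithful. On $N\ot X$, and hence on $N(X\ot Y)$, we have the operator
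\[
\Pi^N=\sum_kp_k^N\ot p_k^{(1)} .
\]
It commutes with $K_x$, and is skew-adjoint when $N$ is unitary.

\begin{lemm}\label{Pi}
Let $y\in U_x$, let $\n$ be the nilradical of $Q$, and let $N$ be a Harish-Chandra module of $L_y$. On $(\Ind_y^xN)(X\ot Y)=N(X\ot Y)$ we have
\[
\Pi^{\Ind_y^xN}=\Pi^N+i\ell(y-x)^{(1)}-\sum_{\alpha\in\n}(\Omega_\alpha-\Omega_{-\alpha}).
\]
\end{lemm}

\begin{proof}
An element of the first space is a function $F$ with values in $N\ot X\ot Y$. It is $Q$-equivariant on the left and satisfies $F(gk)=k^{-1}F(g)$ for $k\in K_x$, where $k$ acts on $X\ot Y$. The identification is $F\mapsto F(1)$. The directions in $\p_y$ contribute $\Pi^N+i\ell(y-x)^{(1)}+\sum_{\alpha\in\n}\alpha^{(1)}$, the last term coming from the normalization of induction.

The rest of $\p_x$ has an orthonormal basis of pairs $p=(e_\alpha+e_{-\alpha})/\sqrt2$, $p'=i(e_\alpha-e_{-\alpha})/\sqrt2$, with $\alpha\in\n$. Modulo $\n$ we have $p\equiv ip'$ and $p'\equiv-ip$, and these elements lie in $\mathfrak k_x$. So each pair contributes
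\[
-ip^{(1)}\big(p'^{(1)}+p'^{(2)}\big)+ip'^{(1)}\big(p^{(1)}+p^{(2)}\big)=-\alpha^{(1)}-(\Omega_\alpha-\Omega_{-\alpha}).\qedhere
\]
\end{proof}

\section{Annular Modules}

Let $s=s_x$. For $0\le c<1$, let $\Omega^c$ be the component of $\Omega$ on whose first factor $\Ad s$ acts by $e^{-2\pi ic}$. Thus $\Omega_\alpha$ belongs to $\Omega^c$ when $\alpha(x)+c\in\Z$, and $\Omega_\h$ belongs to $\Omega^0$. Each $\Omega^c$ commutes with $K_x$. For a Harish-Chandra module $N$ of $L_x$, consider on $N(X\ot Y)$ the equation
\begin{equation}\label{KZ}
w\frac{d\phi}{dw}=B(w)\phi,\qquad
B(w)=\hbar\Big(-\frac12\Pi^N+\frac12\,\frac{w+1}{w-1}\,\Omega^0+\sum_{0<c<1}\frac{w^c}{w-1}\,\Omega^c\Big).
\end{equation}
Restrict it to $w=e^{2\pi it}$, $0<t<1$, with $w^c=e^{2\pi ict}$, and put $b=\hbar\Omega$. Then
\[
\frac{d\phi}{dt}=\Big(\frac bt+O(1)\Big)\phi\quad(t\to0),\qquad
\frac{d(s^{(1)}\phi)}{dt}=\Big(\frac b{t-1}+O(1)\Big)s^{(1)}\phi\quad(t\to1).
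\]
Since $t^b$ is unitary, the equation for $t^{-b}\phi$ has bounded coefficients near $0$, and similarly at $1$. Picard iteration gives unique fundamental solutions $\phi_0,\phi_1$ with
\[
\lim_{t\to0}t^{-b}\phi_0=1,\qquad\lim_{t\to1}(1-t)^{-b}s^{(1)}\phi_1=1 .
\]
We define
\[
\tau^N_{X,Y}=\Sigma\,\phi_1^{-1}\phi_0:N(X\ot Y)\longrightarrow N(Y\ot X).
\]
This is natural in $X$, $Y$ and $N$.

We have $(\Omega^c)^*=\Omega^{1-c}$ for $0<c<1$, and $\hbar$ is imaginary. So on the unit circle the adjoint of $B(w)$ is the coefficient $B(w)$ for the Hermitian dual $N^h$. It follows that
\begin{equation}\label{herm}
\tau^{N^h}=\big((\tau^N)^*\big)^{-1}.
\end{equation}
In particular $\tau^N$ is unitary if $N$ is.

\begin{lemm}\label{ind}
For $y\in U_x$ and a Harish-Chandra module $N$ of $L_y$, we have $\tau^{\Ind_y^xN}=\tau^N$.
\end{lemm}

\begin{proof}
Substitute $\phi=w^{(y-x)^{(1)}}\tilde\phi$ in the equation for $\Ind_y^xN$, and use Lemma \ref{Pi}. Since $-\hbar i\ell/2=1$, the term $(y-x)^{(1)}$ cancels. The substitution commutes with $\Pi^N$ and multiplies $\Omega_\alpha$ by $w^{-\alpha(y-x)}$.

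For $\alpha\in\n$, the coefficients of $\hbar\Omega_\alpha$ and $\hbar\Omega_{-\alpha}$ before the substitution are $w/(w-1)$ and $1/(w-1)$. They become $w^{1-\alpha(y-x)}/(w-1)$ and $w^{\alpha(y-x)}/(w-1)$. As $0<\alpha(y-x)<1$, these are the coefficients in \eqref{KZ} at $y$. If $\alpha$ is not a root of $L_x$, then $\alpha(x)$ and $\alpha(y)$ lie in the same component of $\R\setminus\Z$, so again we obtain the coefficient at $y$. The terms belonging to $\mathfrak l_y$ are unchanged. Finally, the normalizations agree because $s_xe^{2\pi i(y-x)}=s_y$.
\end{proof}

Suppose $y$ is in the interior of $\Delta$, so that $L_y=T_\C$. For $N=\C_{\mu,\nu}$ we have $N(V)=V[\mu]$ and $\Pi^N=\nu^{(1)}$. Put $\lambda=y-\hbar\nu/2$. The substitution $\psi=w^{y^{(1)}}\phi$ turns \eqref{KZ} into the trigonometric KZ equation, namely \eqref{fuchs} with
\begin{equation}\label{ab}
a=\lambda^{(1)}-\hbar\Big(\frac12\Omega_\h+\sum_{\alpha>0}\Omega_{-\alpha}\Big),\qquad b=\hbar\Omega .
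\end{equation}
For any $x\in\Delta$ and $\lambda\in\h$, write
\[
I_x(\mu,\lambda)=\Ind_y^x\C_{\mu,\nu}=I\big(\mu,\,i\ell(\lambda-x)\big).
\]
This module has real infinitesimal character exactly when $\re\lambda=x$. By the proof of Lemma \ref{ind}, the substitution $\psi=w^{x^{(1)}}\phi$ turns its equation into \eqref{fuchs}, \eqref{ab} as well. The resulting operators $\tau(\lambda)$ on the weight spaces do not depend on $x$.

Let $\psi_1=(1+O(w-1))(1-w)^b$ be the normalized solution at $1$. Let $m$ be its monodromy along the counterclockwise loop around $0$, so that $\psi_1$ continues to $\psi_1m$. On the unit circle, $1-w\sim2\pi te^{-\pi i/2}$ as $t\to0$ and $1-w\sim2\pi(1-t)e^{\pi i/2}$ as $t\to1$. Comparing the normalizations gives
\begin{equation}\label{mon}
\phi_1^{-1}\phi_0=g\,e^{\pi ib}\,m\,g^{-1},\qquad g=(2\pi)^be^{-\pi ib/2}.
\end{equation}

\begin{prop}\label{principal}
The functor $V\mapsto V[\mu]$ and the operators $\tau(\lambda)$ satisfy \eqref{hex}. On the resulting module $P(\mu,\lambda)$, the element $z_X$ acts by the scalar $\chi_{\bar X}\big(e^{2\pi i(\lambda-\hbar\mu/2)}\big)$.
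\end{prop}

\begin{proof}
We first treat special values of $\lambda$. Let $M$ be a simple object with lowest weight $-\Lambda$. On the functor $V\mapsto M\ot V$ define
\[
\tau'_{X,Y}=(1_{M\ot Y}\ot\theta_X)\,\sigma_{X,M\ot Y}\,(\sigma_{M,X}\ot1_Y).
\]
Naturality of $\sigma$ and the identity $\theta_{X\ot Y}=\sigma_{Y,X}\sigma_{X,Y}(\theta_X\ot\theta_Y)$ give \eqref{hex}. Now evaluate $z_X$ by \eqref{factor}. The twist cancels the crossing of $\bar X$ with $X$, and the loop slides off $V$. What remains is the Hopf link of $\bar X$ and $M$. Thus $z_X$ acts by $\chi_{\bar X}(q^{-2(\Lambda+\rho)})$.

With the associators written out,
\[
\tau'_{X,Y}=\Sigma\,e^{\pi ib}\,\Phi(a',b)\,e^{2\pi ia'}\,\Phi(a',b)^{-1},\qquad a'=\hbar\big(\Omega_{M,X}+\tfrac12C_X\big).
\]
The product of the last three factors is the monodromy $m$ of \eqref{fuchs} for the pair $(a',b)$.

Pass to the coinvariants of $M\ot V$ under the positive root vectors. Let $v_0\in M$ be a lowest weight vector. If $\Lambda$ is sufficiently dominant relative to $V$, the map $v\mapsto[v_0\ot v]$ identifies $V$ with these coinvariants. For $V=X\ot Y$, the operator $\Omega_{M,X}$ becomes
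\[
-\Lambda^{(1)}-\sum_{\alpha>0}\big(e_\alpha^{(1)}+e_\alpha^{(2)}\big)e_{-\alpha}^{(1)} .
\]
For an orthonormal basis $(h_k)$ of $\h_\R$ we have $2\sum_{\alpha>0}e_\alpha e_{-\alpha}=C-\sum h_k^2+2\rho$. On $(X\ot Y)[\mu]$ we also have $\sum(h_k^{(1)})^2=\mu^{(1)}-\Omega_\h$. So $a'$ becomes the operator $a$ of \eqref{ab}, with
\begin{equation}\label{special}
\lambda=\hbar(\mu/2-\Lambda-\rho).
\end{equation}
Since $2\Omega=C_{X\ot Y}-C_X-C_Y$, formula \eqref{mon} shows that $\tau(\lambda)$ is obtained from $\tau'$ by conjugating with the natural automorphism $(2\pi)^{\hbar C/2}e^{-\pi i\hbar C/4}$ of $V\mapsto V[\mu]$. This proves both assertions, for fixed objects, at the values \eqref{special} with $\Lambda$ sufficiently dominant.

For fixed objects, both assertions are identities between holomorphic functions of $(\hbar,\lambda)$, with $\lambda\in\h$ and $\hbar$ in a thin strip around $i\R$. Indeed, the Picard iterations converge locally uniformly as long as $\|t^{\pm b}\|\le t^{-1/4}$ for $0<t<1$. Expand the difference of the two sides at $(0,0)$ into homogeneous polynomials. We have shown that it vanishes on the rays \eqref{special}, $\hbar\in i\R_{>0}$. So each polynomial vanishes at $(1,\mu/2-\Lambda-\rho)$ for all sufficiently dominant $\Lambda$, and is therefore zero.
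\end{proof}

Now let $N$ be a subquotient of a finite direct sum of principal series of $L_x$. By naturality, $\tau^N$ satisfies \eqref{hex}, and Lemma \ref{trace} gives a module $\M(x,N)$ with spaces $N(V)$. It is a $*$-representation when $N$ is unitary. We have
\begin{equation}\label{Mind}
\M(x,\Ind_y^xN)=\M(y,N),\qquad\M(x,I_x(\mu,\lambda))=P(\mu,\lambda).
\end{equation}

\section{Representations}

The next proposition recovers the action of $L_x$ from the holonomy. Its proof adapts a classical observation on Fuchsian systems: if all exponents are purely imaginary, a flat subbundle has degree zero and hence is constant.

\begin{prop}\label{sub}
Let $N$ be a subquotient of a finite direct sum of modules $I_x(\mu_k,\lambda_k)$ with $\re\lambda_k=x$. Every submodule of $\M(x,N)$ is $\M(x,N_0)$ for a Harish-Chandra submodule $N_0\subseteq N$.
\end{prop}

\begin{proof}
By taking preimages we may assume that $N$ is the direct sum itself. Let $E(V)\subseteq N(V)$ be a submodule. Fix $X,Y$, and put $E=E(X\ot Y)$ and $d=\dim E$. We first show that $E$ is invariant under $s^{(1)}$ and $\Pi^N$.

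Both $\Sigma$ and $b$ are morphisms of $\ca$. So $E$ is invariant under $b$ and $\phi_1^{-1}\phi_0$, and by \eqref{mon} also under $m$. Thus $\psi_1(w)E$ is single-valued on $\C\setminus\{0,1\}$. Choose $0\ne e\in\bigwedge^dE$. Put $\beta=\tr(b|_E)\in i\R$, and choose $\gamma$ with $e^{2\pi i\gamma}=\det(m|_E)$. Then
\[
v(w)=w^{-\gamma}(1-w)^{-\beta}\big(\textstyle\bigwedge^d\psi_1(w)\big)e
\]
is single-valued and holomorphic on $\C\setminus\{0\}$.

The function $\phi=w^{-x^{(1)}}\psi_1$ solves \eqref{KZ}. Let $w$ tend to $0$ or $\infty$ with bounded argument. Then $B(w)$ converges, and by Lemma \ref{Pi} its limits on the $k$th summand are
\begin{align*}
B(0)&=(\lambda_k-x)^{(1)}-\tfrac\hbar2\Omega_\h-\hbar\sum_{\alpha>_x0}\Omega_{-\alpha},\\
B(\infty)&=(\lambda_k-x)^{(1)}+\tfrac\hbar2\Omega_\h+\hbar\sum_{\alpha>_x0}\Omega_\alpha .
\end{align*}
These operators are triangular in a suitably ordered basis of weight vectors, with purely imaginary diagonal entries. Gronwall's inequality in the variable $\log|w|$ gives $\phi=O(|w|^{-\epsilon})$ at $0$ and $\phi=O(|w|^\epsilon)$ at $\infty$, for every $\epsilon>0$.

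Decompose $v=\sum_\kappa v_\kappa$ according to the real eigenvalues $\kappa$ of $x^{(1)}$, acting on the exterior power as a derivation. The components of $(\bigwedge^d\phi)e$ are $w^{\gamma-\kappa}(1-w)^\beta v_\kappa$. Hence $v_\kappa$ is $O(|w|^{\kappa-\re\gamma-\epsilon})$ at $0$ and $O(|w|^{\kappa-\re\gamma+\epsilon})$ at $\infty$. Its Laurent series shows that it is a constant vector times $w^{\kappa-\re\gamma}$. Therefore $(\bigwedge^d\phi)e$ is a scalar function times a constant vector, and the subspace $\phi(w)E$ is constant on the universal cover. Letting $w\to1$ shows that it equals $E$.

Continue around $0$. Since $\psi_1(w)E$ is single-valued, we get $s^{(1)}E=E$. Differentiating gives $B(w)E\subseteq E$. As $B(0)+B(\infty)=-\hbar\Pi^N$, we also get $\Pi^NE\subseteq E$.

Next we show that the spaces $E(V)$ are preserved by every $u\in\Hom_{K_x}(V,W)$. Extend the map $ksk^{-1}\mapsto kuk^{-1}$ continuously to $K$ and average. This gives a conjugation equivariant function $K\to\Hom(V,W)$ with value $u$ at $s$. By Peter--Weyl, the functions
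\[
k\mapsto(\tr_X\ot\mathrm{id})(k^{(1)}u'),\qquad u'\in\Hom_K(X\ot V,X\ot W),
\]
form a dense subspace of the equivariant ones, as $X$ varies. Their values at $s$ therefore fill the finite dimensional space $\Hom_{K_x}(V,W)$. Such a value is a composite of $K$-intertwiners and one operator $s^{(1)}$, so $uE(V)\subseteq E(W)$.

It follows that $E(V)=(N_0\ot V)^{K_x}$ for a $K_x$-submodule $N_0\subseteq N$. Every vector of $N_0\ot X$ is obtained by applying a functional on some $Y$ to an element of $E(X\ot Y)$. Hence $\Pi^N$ preserves $N_0\ot X$. Taking $X$ faithful gives $\p_xN_0\subseteq N_0$.
\end{proof}

\begin{cor}\label{simple}
Let $N$ and $N'$ be simple Harish-Chandra modules with real infinitesimal character, for $L_x$ and $L_{x'}$ respectively.
\begin{enumerate}
\item $\M(x,N)$ is simple.
\item If $\M(x,N)\cong\M(x',N')$, then $x=x'$ and the isomorphism comes from an isomorphism $N\cong N'$.
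\item If $\M(x,N)$ admits inner products making it a $*$-representation, then $N$ is unitary.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is immediate. For (2), index the characters of $\Ze$ by
\[
z_X\mapsto\chi_{\bar X}(e^{2\pi i\eta}),\qquad\eta\in\h/(\mathcal W\ltimes\text{coroot lattice}).
\]
The real part of $\eta$ determines a unique point of $\Delta$, which depends continuously on the character. We call this point the \textit{position}. By Proposition \ref{principal}, $\M(x,N)$ has position $x$. Thus $x=x'$, and we apply Proposition \ref{sub} to the graph of the isomorphism in $\M(x,N\oplus N')$.

For (3), the inner products give linear isomorphisms $N(V)\to N^h(V)$. They commute with the morphisms of $\ca$, and by \eqref{herm} with the rotations. The module $N^h$ is simple with real infinitesimal character. By (2) the isomorphisms come from an invariant sesquilinear form on $N$. This form induces the given inner product on each $(N\ot V)^{K_x}$, so it is positive definite.
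\end{proof}

\begin{prop}\label{irreps}
Every irreducible $*$-representation of $\A$ is equivalent to $\M(x,\pi)$ for exactly one $x\in\Delta$ and $\pi\in\Rr_x$.
\end{prop}

\begin{proof}
Let $F$ be an irreducible $*$-representation. By Schur's lemma $\Ze$ acts by a character, indexed by some $\eta_0$ with $x=\re\eta_0\in\Delta$. By Proposition \ref{free} the spaces $F(V)$ are finite dimensional, so $F$ is a simple module. Fix $V$ with $F(V)\ne0$.

Let $A_\eta$ be the quotient of $\A_{V,V}$ by the maximal ideal of $\Ze$ indexed by $\eta$. A choice of $\Ze$-basis makes the $A_\eta$ a continuous family of algebra structures on one vector space. By Proposition \ref{principal}, the modules $P(\mu,\eta+\hbar\mu/2)$ give homomorphisms
\[
\Theta_\eta:A_\eta\longrightarrow\bigoplus_\mu\End V[\mu],
\]
continuous in $\eta$. If $\re\eta$ is in the interior of $\Delta$, these modules are simple and pairwise non-isomorphic by Corollary \ref{simple}. Then $\Theta_\eta$ is surjective, and hence bijective by Proposition \ref{free}.

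Let $f\in\A_{V,V}$, and let $c_\eta$ be the characteristic polynomial of $\Theta_\eta(f)$. We have $c_\eta(f)=0$ in $A_\eta$ when $\re\eta$ is interior, and so at $\eta_0$ by continuity. Hence every element of $\ker\Theta_{\eta_0}$ is nilpotent, and this ideal lies in the radical. Every simple $A_{\eta_0}$-module is therefore a composition factor of $\Theta_{\eta_0}$.

Thus $F$ is a subquotient of $P(\mu,\lambda)=\M(x,I_x(\mu,\lambda))$ for some $\mu$, with $\lambda=\eta_0+\hbar\mu/2$. Since $\re\lambda=x$, Proposition \ref{sub} gives $F\cong\M(x,N)$ with $N$ simple. Unitarity of $N$ and uniqueness follow from Corollary \ref{simple}.
\end{proof}

On $U_0$ this corresponds to the comparison theorem of Arano \cite{Ar}, whose proof is different.

\section{Centralizer Algebras}

Fix $x\in\Delta$ and a compact set $S\subseteq U_x$. Let $\widehat L_S$ be the set of irreducible unitary representations of $L_x$ that occur in some $I_x(\mu,\lambda)$ with $\re\lambda\in S$. It is closed in the unitary dual, by facts (b) and (d) of Section \ref{complex}. Let $D_S(V,W)$ be the space of families $(\beta[\pi])_{\pi\in\widehat L_S}$ with $\beta\in C^*(L_x)\ot\Hom(V,W)$.

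These spaces form a $C^*$-category, since $D_S(V,V)$ is a corner of a quotient of $C^*(L_x)\ot\End V$. As $\widehat L_S$ is closed, the irreducible representations of $D_S(V,V)$ are exactly the nonzero spaces $\pi(V)$ with $\pi\in\widehat L_S$. They are finite dimensional.

\begin{lemm}\label{bounded}
The category $D_S$ contains all $K_x$-intertwiners, including the identities, and it contains the operators $\Pi$.
\end{lemm}

\begin{proof}
Let $e_V$ be the projection onto $\pi(V)$. For $\pi\in\widehat L_S$ and a unit vector $v\in\pi(V)$, fact (c) gives
\[
\sum_k\|\pi(p_k)v\|^2\le\sum_k\|\pi(ip_k)v\|^2+|\im\nu|^2+4|\rho_x|^2 .
\]
The first sum on the right is bounded in terms of $V$, because $v$ is $K_x$-invariant. Also $\im\nu\in\ell(S-x)$. So for each $\zeta\in\mathfrak l_x$ the operators $\pi(\zeta)e_V$ are bounded uniformly on $\widehat L_S$.

Let $\varphi_n\in C_c^\infty(L_x)$ be an approximate identity. Since $\|(\pi(e^\zeta)-1)e_V\|\le\|\pi(\zeta)e_V\|$, we have $\pi(\varphi_n)e_V\to e_V$ uniformly. This proves the first claim. The operator $\pi(p_k)\pi(\varphi_n)$ is the image of an element of $C_c^\infty(L_x)$. For $V=X\ot Y$, skew-adjointness gives
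\[
\big\|e_V\,\Pi\,(\pi(\varphi_n)-1)e_V\big\|\le\sum_k\|p_k^{(1)}\|\,\|\pi(p_k)e_V\|\,\|(\pi(\varphi_n)-1)e_V\|,
\]
which tends to $0$ uniformly. This proves the second claim.
\end{proof}

We may therefore solve \eqref{KZ} in the unital $C^*$-algebra $D_S(X\ot Y,X\ot Y)$. So the rotations act on the representations $\M(x,\pi)$, $\pi\in\widehat L_S$, by elements of $D_S$. By \eqref{factor} we obtain a $*$-functor
\[
\Theta_S:C^*(\A)_{V,W}\longrightarrow D_S(V,W).
\]

\begin{prop}\label{chart}
The map $(y,\pi)\mapsto\Ind_y^x\pi$, for $y\in S$ and $\pi\in\Rr_y$, is a bijection onto $\widehat L_S$. The maps $\Theta_S$ are surjective.
\end{prop}

\begin{proof}
Let $N$ be a simple module of $L_y$ with real infinitesimal character. Then $\M(x,\Ind_y^xN)=\M(y,N)$ is simple, so $\Ind_y^xN$ is simple. Together with Corollary \ref{simple}(2), this shows that the map is well defined and injective.

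Let $\pi'\in\widehat L_S$. It occurs in $I_x(\mu,\lambda)=\Ind_y^xI_y(\mu,\lambda)$, where $y=\re\lambda\in S$. By exactness and what we just proved, $\pi'\cong\Ind_y^xN$ for a composition factor $N$ of $I_y(\mu,\lambda)$. Since $\M(y,N)\cong\M(x,\pi')$, Corollary \ref{simple}(3) shows that $N$ is unitary. So the map is onto.

By Corollary \ref{simple}, the irreducible representations of $D_S(V,V)$ now restrict to irreducible and pairwise inequivalent representations of the image of $\Theta_S$. A $C^*$-subalgebra of a type I algebra with this property is the whole algebra, by the Stone--Weierstrass theorem of \cite[\S11.1]{Di}. For $V\ne W$, take a corner of the result for $V\oplus W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Send $f\in C^*(\A)_{V,W}$ to the family of its actions in the representations $\M(y,\pi)$. This respects products and adjoints, and it is isometric by Proposition \ref{irreps}. By \eqref{Mind}, its restriction to a compact set $S\subseteq U_x$ is $\Theta_S(f)$. Hence the family lies in $\D_\ell(V,W)$. By Proposition \ref{chart}, every family \eqref{local} on $S$ is such a restriction.

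The elements $z_X$ are central in $C^*(\A_{V,V})$, and the position is a continuous function of their values. By functional calculus, each $g\in C(\Delta)$ defines a central element acting on $\M(y,\pi)$ by $g(y)$.

Now let $f\in\D_\ell(V,W)$. Cover $\Delta$ by the interiors of finitely many compact sets $S_k$ on which \eqref{local} holds. Choose $f_k\in C^*(\A)_{V,W}$ agreeing with $f$ on $S_k$. If $(g_k)$ is a subordinate partition of unity, then $\sum g_kf_k$ is mapped to $f$.
\end{proof}

To compare different values of $q$ we stretch the alcove, without changing the distance to any nearby wall. We also keep track of gradings. Suppose a category is faithfully graded by a finite abelian group $\Gamma$. Then $\widehat\Gamma$ acts on $C^*(\A)$ through the degrees of loops. Given two such categories and a degree preserving bijection between their simple objects, call an isomorphism of their tube $C^*$-algebras \textit{graded} if it commutes with $\widehat\Gamma$ and preserves the units of the centralizer algebras. For $\Rep(K_q)$, the group $\widehat\Gamma$ is the center of $K$.

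\begin{prop}\label{stretch}
For $0<q,q'<1$ there is a graded isomorphism between the tube $C^*$-algebras of $\Rep(K_{q'})$ and $\Rep(K_q)$.
\end{prop}

\begin{proof}
Let $\ell'$ correspond to $q'$, and let $m_j>0$ be the numbers with $\sum_{j=0}^rm_ja_j=1$. The coordinates $v_j=\ell m_ja_j$ identify $\Delta$ with the simplex $v_j\ge0$, $\sum v_j=\ell$. Define $v_j'=\ell'm_ja_j$ in the same way. Choose $0<\epsilon<\min(\ell,\ell')/(r+1)$, and define $h:\Delta\to\Delta$ by
\[
v_j'\circ h=\min(v_j,\epsilon)+\frac{\ell'-c}{\ell-c}\,\max(v_j-\epsilon,0),\qquad c=\sum_k\min(v_k,\epsilon).
\]
The same formula with $\ell$ and $\ell'$ exchanged defines the inverse. So $h$ is a homeomorphism preserving each open face, and $L_{h(y)}=L_y$. For $f\in\D_{\ell'}(V,W)$ put
\[
(h^*f)(y,\pi)=f(h(y),\pi).
\]

We claim that $h^*f\in\D_\ell(V,W)$. Fix $x$ and set $u(y)=\ell'(h(y)-h(x))-\ell(y-x)$. If $a_j(x)=0$, then $\ell'a_j(h(y))=\ell a_j(y)$ for $y$ near $x$. So on a small compact neighborhood $S$ of $x$, the simple roots of $L_x$ vanish on $u(y)$, and $\xi_{u(y)}$ is a character of $L_x$. Let $\beta$ represent $f$ near $h(x)$. After shrinking $S$ we have
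\[
(h^*f)(y,\pi)=\beta\big[(\Ind_y^x\pi)\ot\xi_{u(y)}\big]=\beta_{u(y)}[\Ind_y^x\pi]\qquad(y\in S).
\]
Here induction refers to $\ell$, and $\beta_u$ is the image of $\beta$ under the automorphism of $C^*(L_x)$ given by multiplication by $\xi_u$.

The map $y\mapsto\beta_{u(y)}$ is norm continuous. Hence $h^*f|_S$ is a uniform limit of families $\sum_kg_k(y)\beta_{u(y_k)}[\Ind_y^x\pi]$, where $(g_k)$ is a partition of unity on $S$. By the proof of Theorem \ref{main}, $D_S(V,W)$ is closed and stable under multiplication by continuous functions of the position. So it contains $h^*f|_S$, which proves the claim. Exchanging $q$ and $q'$ shows that $h^*$ is an isomorphism.

It remains to check equivariance. Let $z$ be central in $K$, and let $\gamma_z$ be the automorphism that multiplies $\rot_{X,Y}$ by the scalar through which $z$ acts on the simple object $X$. The construction in Section 3 makes sense for any $s\in K$, and is equivariant under conjugation. Replacing $s$ by $zs$ does not change \eqref{KZ}, and multiplies $\tau_{X,Y}$ by that same scalar. There are a symmetry $\varpi$ of $\Delta$ and an element $k$ of the normalizer of $T$ such that $zs_y=ks_{\varpi(y)}k^{-1}$ for all $y$. Consequently
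\[
(\gamma_zf)(y,\pi)=(1\ot k)\,f(\varpi(y),\pi\circ\Ad k)\,(1\ot k)^{-1}.
\]
This formula does not involve $\ell$. The symmetry $\varpi$ permutes the functions $m_ja_j$, so it commutes with $h$. Hence $h^*$ commutes with $\gamma_z$.
\end{proof}

\begin{lemm}\label{graded}
Graded isomorphisms pass to Deligne products, to the full subcategories given by subgroups of $\Gamma$, and to twists by a $3$-cocycle $\omega$ on $\Gamma$. If $\Gamma$ is cyclic, the tube $C^*$-algebras of $\ca$ and $\ca^\omega$ are graded isomorphic.
\end{lemm}

\begin{proof}
The tube algebra of a Deligne product is the tensor product of the tube algebras, and its universal completion is the maximal tensor product. This gives the first case.

Let $\Gamma_0\le\Gamma$, and let $\A^0$ be the tube algebra of the corresponding subcategory. We show that $C^*(\A^0)\to C^*(\A)$ is injective. Let $\varphi$ be a vector state of $\A^0_{V,V}$ in a $*$-representation of $\A^0$. Extend it by zero on loops of degree outside $\Gamma_0$. If $0\ne f\in\A_{V,W}$ with $W$ simple, then $W$ has the degree of $V$. Split $f=\sum f_c$ according to the cosets $c$ of $\Gamma_0$ containing the degrees of the loops. For $X$ simple with degree in $c$, the element
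\[
u_c=d(X)^{-1/2}(1_W\ot\bar R_X^*)\cdot\rot_{\bar X,W\ot X}
\]
has loop $X$ and satisfies $u_c\cdot u_c^\#=1$. Thus $g_c=u_c^\#\cdot f_c$ lies in the annular category of the subcategory, and $\varphi(f^\#\cdot f)=\sum_c\varphi(g_c^\#\cdot g_c)\ge0$. By \cite[Corollary 4.5]{GJ}, this positivity implies that $\varphi$ is a vector state of a $*$-representation of $\A$. So the map is isometric on each centralizer algebra, and hence injective.

By averaging, its image is the fixed point algebra of $\Gamma_0^\perp$ in the corner determined by the objects of the subcategory. A graded isomorphism preserves this subalgebra.

Finally, $\ca^\omega$ is the subcategory of $\ca\boxtimes\mathrm{Vec}_\Gamma^\omega$ given by the diagonal of $\Gamma\times\Gamma$, so the first two cases apply. The tube algebra of $\mathrm{Vec}_\Gamma^\omega$ is a direct sum of twisted group algebras of $\Gamma$, one for each weight. If $\Gamma$ is cyclic, then $H^2(\Gamma,\mathbb T)=0$, so it is graded isomorphic to the tube algebra of $\mathrm{Vec}_\Gamma$. This gives the last claim.
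\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}, parts (2) and (3)]
For connected semisimple $K$, the category $\Rep(K_q)$ lies in the Deligne product of the categories of the simply connected simple factors. It is the subcategory given by a subgroup of the grading group. So (2) follows from Proposition \ref{stretch} and Lemma \ref{graded}.

By \cite[Section 3]{NY}, the convolution $*$-algebra of $G_q$ is isomorphic to $\bigoplus_{V,W}\A_{V,W}\ot\Hom(\C^{\dim V},\C^{\dim W})$, with the sum over simple objects. The dimensions $\dim V$ do not depend on $q$, so (3) follows from (2).
\end{proof}

\section{Examples}

\subsection{TLJ categories}
For $\delta=q+q^{-1}$, the category $TLJ(\delta)$ is the nontrivial twist of $\Rep(SU_q(2))$. By Lemma \ref{graded} we may ignore the twist. Let $\delta>2$. The alcove is an interval, with $L_x=\C^\times$ in the interior and $L_x=SL_2(\C)$ at the two ends. All weight multiplicities are one, so the centralizer algebras are abelian.

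At an interior point, $\Rr_x$ consists of the characters $\C_{m,0}$, $m\in\Z$. At an end it consists of the $I(m,0)$ with $m\ge0$, the complementary series, and the trivial representation. In the dual of $SL_2(\C)$, the complementary series runs from $I(0,0)$ to an end where it converges to both the trivial representation and $I(2,0)$ \cite{Fe}.

Theorem \ref{main} now gives the spectrum in weight $k$. For each $0<m\le k$ with $k-m$ even, the two copies of $\Delta$ labelled by $\pm m$ join at both ends to form a circle. For even $k$ there is also the copy labelled by $0$, prolonged at each end by a complementary series. If $k=0$, this is a closed interval. If $k>0$, its two ends are attached to two distinct points of the circle $m=2$. This is the space $X_k$ of \cite{GJ}.

We can also describe the off-diagonal parts, which \cite{GJ} left open. Regard the $X_k$ as open subsets of the spectrum of $C^*(\A)$. Then $C^*(\A)_{k,n}$ is an imprimitivity bimodule, given by a line bundle on $X_k\cap X_n$. This set is open in a graph, so the bundle is trivial and $C^*(\A)_{k,n}\cong C_0(X_k\cap X_n)$.

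\subsection{The undeformed case}
At $q=1$ the Drinfeld double has group $C^*$-algebra $K\ltimes C(K)$. So $C^*(\A)_{V,W}$ is the space of continuous conjugation equivariant functions $K\to\Hom(V,W)$. For $SU(2)$, the spectrum in weight $k$ consists of $k+1$ intervals with common endpoints, which is the space $Y_k$ of \cite{GJ}.

\begin{proof}[Proof of Theorem \ref{indep}, part (1)]
By Proposition \ref{stretch}, it remains to distinguish $q=1$ from $q<1$. For every $q$, the spectrum of $C^*(\A)$ splits into $|Z(K)|$ nonempty clopen subsets, according to the central character of the weights.

Let $q=1$ and let $V$ be simple. A projection in $C^*(\A_{V,V})$ has value $0$ or $1$ at the identity of $K$, and has constant rank. So the spectrum of $C^*(\A_{V,V})$ is connected. Two simple objects with the same central character have a common weight, so their spectra meet. Hence the spectrum of $C^*(\A)$ has exactly $|Z(K)|$ components.

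Let $q<1$. In rank one, each circle $m\ge3$ above is a component, so there are infinitely many. In higher rank, $L_0=G$ has Kazhdan's property (T). By Theorem \ref{main} at $x=0$, its trivial representation gives an open point of the spectrum of $C^*(\A)$. This point is also closed, because $C^*(\A)$ acts by compact operators in every irreducible representation. It is not the only point with trivial central character. So in every rank there are more than $|Z(K)|$ components.
\end{proof}

\begin{cor}\label{sun}
For each $n\ge2$, the rigid $C^*$-tensor categories with the fusion rules of $SU(n)$ have exactly two tube $C^*$-algebras up to isomorphism.
\end{cor}

\begin{proof}
Every such category is unitarily monoidally equivalent to $\Rep(SU_q(n))^\omega$, for some $0<q\le1$ and some $3$-cocycle $\omega$ on $\Z/n$ \cite{KW,Jo}. Apply Lemma \ref{graded} and Theorem \ref{indep}(1).
\end{proof}

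\begin{thebibliography}{DNTY}

\bibitem[Ar]{Ar} Y. Arano, \textit{Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups}, Comm. Math. Phys. 351 (2017), arXiv:1605.00866.

\bibitem[Ba]{Ba} P. Baumann, \textit{Another proof of Joseph and Letzter's separation of variables theorem for quantum groups}, Transform. Groups 5 (2000).

\bibitem[BD]{BD} P. Bernat and J. Dixmier, \textit{Sur le dual d'un groupe de Lie}, C. R. Acad. Sci. Paris 250 (1960).

\bibitem[BHLZ]{BHLZ} A. Beliakova, K. Habiro, A. Lauda and M. \v Zivkovi\'c, \textit{Trace decategorification of categorified quantum $\mathfrak{sl}_2$}, Math. Ann. 367 (2017).

\bibitem[BM]{BM} D. Barbasch and A. Moy, \textit{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Br]{Br} A. Brochier, \textit{A Kohno--Drinfeld theorem for the monodromy of cyclotomic KZ connections}, arXiv:1011.4285.

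\bibitem[Di]{Di} J. Dixmier, \textit{$C^*$-algebras}, North-Holland, 1977.

\bibitem[DNTY]{DNTY} K. De Commer, S. Neshveyev, L. Tuset and M. Yamashita, \textit{Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations}, arXiv:1712.08047.

\bibitem[Du]{Du} M. Duflo, \textit{Repr\'esentations irr\'eductibles des groupes semi-simples complexes}, Lecture Notes in Math. 497, Springer, 1975.

\bibitem[EG]{EG} P. Etingof and N. Geer, \textit{Monodromy of trigonometric KZ equations}, arXiv:math/0611003.

\bibitem[En]{En} B. Enriquez, \textit{Quasi-reflection algebras and cyclotomic associators}, Selecta Math. 13 (2007).

\bibitem[Fe]{Fe} J. M. G. Fell, \textit{The dual spaces of $C^*$-algebras}, Trans. Amer. Math. Soc. 94 (1960).

\bibitem[Gi]{Gi} O. Giselsson, \textit{$q$-Independence of the Jimbo--Drinfeld quantization}, arXiv:1811.01864.

\bibitem[GJ]{GJ} S. K. Ghosh and C. Jones, \textit{Annular representation theory for rigid $C^*$-tensor categories}, J. Funct. Anal. 270 (2016), arXiv:1502.06543.

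\bibitem[JL]{JL} A. Joseph and G. Letzter, \textit{Separation of variables for quantized enveloping algebras}, Amer. J. Math. 116 (1994).

\bibitem[Jo]{Jo} B. Jordans, \textit{A classification of $SU(d)$-type $C^*$-tensor categories}, Internat. J. Math. 25 (2014).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \textit{Tensor structures arising from affine Lie algebras III}, J. Amer. Math. Soc. 7 (1994).

\bibitem[Kn]{Kn} A. W. Knapp, \textit{Representation theory of semisimple groups}, Princeton University Press, 1986.

\bibitem[KW]{KW} D. Kazhdan and H. Wenzl, \textit{Reconstructing monoidal categories}, Adv. Soviet Math. 16 (1993).

\bibitem[LN]{LN} P. Li and D. Nadler, \textit{Uniformization of semistable bundles on elliptic curves}, Adv. Math. 380 (2021).

\bibitem[Lu]{Lu} G. Lusztig, \textit{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem[MV]{MV} A. Monk and C. Voigt, \textit{Complex quantum groups and a deformation of the Baum--Connes assembly map}, arXiv:1804.09384.

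\bibitem[NT1]{NT1} S. Neshveyev and L. Tuset, \textit{Notes on the Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the category of $U_q\g$-modules}, arXiv:0711.4302.

\bibitem[NT2]{NT2} S. Neshveyev and L. Tuset, \textit{The Dirac operator on compact quantum groups}, J. Reine Angew. Math. 641 (2010).

\bibitem[NY]{NY} S. Neshveyev and M. Yamashita, \textit{A few remarks on the tube algebra of a monoidal category}, arXiv:1511.06332.

\bibitem[PSV]{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, \textit{Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions}, arXiv:1511.07329.

\bibitem[PV]{PV} S. Popa and S. Vaes, \textit{Representation theory for subfactors, $\lambda$-lattices and $C^*$-tensor categories}, Comm. Math. Phys. 340 (2015).

\bibitem[So]{So} M. Solleveld, \textit{On the classification of irreducible representations of affine Hecke algebras with unequal parameters}, Represent. Theory 16 (2012).

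\bibitem[VY]{VY} C. Voigt and R. Yuncken, \textit{Complex semisimple quantum groups and representation theory}, Lecture Notes in Math. 2264, Springer, 2020, arXiv:1705.05661.

\end{thebibliography}

\end{document}
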